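\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\cali}[1]{\mathscr{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}

\title{Equidistribution on curves and the Lang--Siegel problem for endomorphisms of $\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given an endomorphism $f$ of $\PP^2$ of degree at least $2$ and two curves $C$ and $Y,$ we prove that the points of $C\cap f^{-n}(Y)$ equidistribute towards the trace of the Green current on $C.$ The only hypotheses concern the exceptional set of $f,$ which is empty for a generic map. This solves the dynamical Lang--Siegel problem on $\PP^2$ over complex function fields, for maps and targets with constant coefficients.
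\end{abstract}

\section{Introduction}\label{sec intro}
Consider a holomorphic endomorphism $f$ of $\PP^2$ of algebraic degree $d\geq2$ and its Green current $T.$ Let $\gamma$ be a non-constant holomorphic map from a compact connected Riemann surface $B$ to $\PP^2,$ and set $\gamma_n:=f^n\circ\gamma.$ If a curve $Y$ of degree $s$ does not contain $\gamma_n(B),$ then $\gamma_n^*[Y]$ is a divisor of degree $sd^n\deg\gamma$ on $B.$ When $\gamma$ is the normalization of a curve $C,$ this divisor is the intersection $C\cap f^{-n}(Y).$

The map $\gamma$ is also a point of $\PP^2$ over the function field $\CC(B).$ The height of its $n$-th iterate is $d^n\deg\gamma,$ and the local height with respect to $Y$ at a place $t\in B$ is the multiplicity of $\gamma_n^*[Y]$ at $t.$ The \textit{dynamical Lang--Siegel problem} asks whether local heights are negligible compared with the height along an orbit \cite{silverman,matsuzawa1}. Ramification is an obstruction. Let $\kappa_{-n}(a)$ be the largest local degree of $f^n$ at a point of $f^{-n}(a),$ and define the \textit{exceptional set}
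$$E:=\{a\in\PP^2\,|\,\lim\kappa_{-n}(a)^{1/n}\geq d\}.$$
It is a proper algebraic set, empty for a generic $f.$ With the multiplicity condition of \cite{matsuzawa1}, the geometric form of the problem is the following.

\begin{problem}\label{pb LS}
Assume that $Y\cap E=\varnothing.$ Are the multiplicities of $\gamma_n^*[Y]$ of order $o(d^n)$?
\end{problem}

We give a positive answer by determining the limit of $d^{-n}\gamma_n^*[Y].$ The result also allows $Y$ to meet $E.$ The components of $E$ of dimension $1$ are lines, whose union we denote by $\cali L.$ We denote by $\cali A$ the finite set formed by the isolated points of $E$ and by the superattracting cycles of the maps induced on these lines, see Section \ref{sec exc}.

\begin{theorem}\label{th main}
Let $Y$ be a curve of degree $s$ which does not meet $\cali A$ and contains no line of $\cali L.$ Let $\gamma:B\to\PP^2$ be non-constant with $\gamma(B)\not\subset\cali L,$ and let $\cali N$ be an infinite set of integers $n\geq0$ such that $\gamma_n(B)\not\subset Y.$ Assume that, for each of the finitely many points $t$ of $\gamma^{-1}(\cali L),$
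\begin{equation}\label{eq hyp}
d^{-n}\log\dist(\gamma_n(t),Y)\to0\quad\text{along }\cali N.
\end{equation}
Then the measures $d^{-n}\gamma_n^*[Y]$ converge to $s\,\gamma^*T$ along $\cali N.$ In particular, if $Y\cap E=\varnothing,$ the convergence holds for every non-constant $\gamma.$
\end{theorem}

The measure $\gamma^*T$ has continuous local potentials, hence no atom. This gives the answer to Problem \ref{pb LS}, uniformly in the place, and the finiteness of integral points in orbits.

\begin{corollary}\label{cor LS}
Under the hypotheses of Theorem \ref{th main}, the largest multiplicity of $\gamma_n^*[Y]$ is $o(d^n)$ along $\cali N.$ For every finite set $S\subset B,$ only finitely many $n\in\cali N$ satisfy $\gamma_n^{-1}(Y)\subset S.$
\end{corollary}

Condition \eqref{eq hyp} cannot be removed. Take $f=[X_0^d:X_1^d:X_2^d],$ the line $C=\{X_0=X_1\}$ and a general line $Y$ through $[1:1:0].$ Then $C\cap f^{-n}(Y)$ is a single point for all $n.$ On the other hand, this condition only involves the one-dimensional dynamics on $\cali L.$ By Silverman's theorem \cite[Theorem E]{silverman}, it holds as soon as $f,$ $Y$ and $\gamma(B)$ are defined over $\overline{\mathbb Q}$ and $Y\cap\cali L$ contains no periodic point. We do not obtain a speed of convergence. The proof does not cover number fields, maps or targets with non-constant coefficients, or hypersurfaces of $\PP^k$ with $k\geq3.$

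In dimension $1,$ the Lang--Siegel problem was solved over number fields by Silverman \cite{silverman}, who applied Roth's theorem to preimages of the target. In higher dimension, Matsuzawa \cite{matsuzawa1} solved it for targets of dimension $0.$ For targets of positive dimension, the general results assume Vojta's conjecture \cite{yasufuku,matsuzawa1} or discard a set of iterates of Banach density zero \cite{matsuzawa2}. To our knowledge, the question was also open for curves of $\PP^2$ in the geometric setting above.

On the analytic side, the case of an invariant curve $C$ reduces to the theorem of Brolin, Lyubich and Freire--Lopes--Ma\~n\'e \cite{brolin,lyubich,flm}. The convergence of the currents $d^{-n}(f^n)^*[Y]$ is due to Forn\ae ss--Sibony \cite{fs2}, Favre--Jonsson \cite{fj} and Dinh--Sibony \cite{ds}. Taflin \cite{taflin} proved that it is exponentially fast, on $\PP^k$ and on certain periodic subvarieties. Such estimates apply to almost every curve in a family covering $\PP^2,$ but not to a prescribed wandering curve.

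The scheme of our proof comes from \cite{taflin}, which builds on \cite{fs2,fj,ds}. If the convergence fails, the continuity of the Green potential produces a disc in a sublevel set of the potentials. This disc is moved by a Lojasiewicz inequality whose exponent is a local multiplicity of the iterates, and the outcome is compared with an a priori bound. The exceptional set is treated through the dynamics induced on it. These tools are set up in Sections \ref{sec exc}, \ref{sec sh} and \ref{sec disc}.

In \cite{taflin}, the image of a ball contains a ball, which cannot lie too close to $Y.$ The image of a disc can, so another a priori bound is needed. We use the fact that a plane curve of degree $\delta$ solves a differential equation of degree $O(\delta^{2/3})$ (Section \ref{sec ode}). Auxiliary differential equations were used in Diophantine approximation by Kolchin \cite{kolchin} and Osgood \cite{osgood}. In Section \ref{sec equi} we show that $\gamma_{n-m}$ almost solves, on the whole of $B,$ the equation of a component of $f^{-m}(Y).$ Here we work with limits of subharmonic functions, in the manner of Eremenko--Sodin \cite{es}. This is only possible near an irregular singular point of the equation. A length-area argument then shows that this point belongs to $E.$

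The symbols $\lesssim,$ $\gtrsim$ and the letters $c,C>0$ involve constants which are independent of $n.$ Inequalities are meant for $n$ large in $\cali N.$ \textit{To extract} means to replace $\cali N$ by an infinite subset. A \textit{disc} in $B$ is a closed coordinate disc. A dot denotes the derivative with respect to a local coordinate $t$ on $B,$ and $dd^c\log|t|$ is the Dirac mass at $0.$

\section{Lojasiewicz inequalities and exceptional sets}\label{sec exc}
We use the classical Lojasiewicz inequality in the following form. If finitely many homogeneous polynomials are at most $\epsilon$ at a unit vector, then the corresponding point of $\PP^2$ is within distance $C\epsilon^c$ of their common zero set. For the iterates of $f,$ we need the exponent. The next lemma is a simple case of \cite[Lemma 4.3]{ds} and \cite[Section 3]{taflin}.

\begin{lemma}\label{le loja}
Let $a\in\PP^2,$ $k\geq1$ and $\kappa=\kappa_{-k}(a).$ There are a neighborhood $U$ of $a$ and a constant $C_k$ such that
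$$\dist(p,f^{-k}(a))\leq C_k\dist(f^k(p),a)^{1/\kappa},\qquad \diam K\leq C_k(\diam f^k(K))^{1/\kappa}$$
for every point $p$ and every connected set $K$ in $f^{-k}(U).$
\end{lemma}
\begin{proof}
If $U$ is a small ball, each component of $f^{-k}(U)$ contains one preimage of $a$ and is a ramified covering of $U$ of degree at most $\kappa.$ A coordinate function on this component is a root of a monic polynomial of degree at most $\kappa,$ whose coefficients are holomorphic on $U.$ The roots are $1/\kappa$-H\"older functions of the coefficients. After shrinking $U,$ this gives the first inequality. It also shows that the values of the coordinate on $K$ lie in $\kappa$ discs of radius $C(\diam f^k(K))^{1/\kappa}.$ The second inequality follows since $K$ is connected.
\end{proof}

The definition of $E$ relies on the following result of Dinh \cite{dinh}.

\begin{theorem}\label{th dinh}
The limit $\kappa_-=\lim\kappa_{-n}^{1/n}$ exists at every point of $\PP^2.$ For each $\lambda>1,$ the set $\{\kappa_-\geq\lambda\}$ is a proper algebraic set, mapped into itself by $f.$
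\end{theorem}

Let $L$ be an irreducible curve in $E.$ Above a very general point of $L,$ the local degree of $f^n$ is the product of the ramification indices of $f$ along a chain of curves ending at $L.$ Only the finitely many critical curves contribute. A curve which occurs twice in the chain is periodic, and $L$ is then in its cycle. It follows that $L$ has some period $j$ and that the ramification index of $f^j$ along $L$ is at least $d^j.$ Comparing degrees, we get $f^{-j}(L)=L.$ Such a curve is a line \cite{fs1,cln}.

So the union $\cali L$ of these curves is a union of lines and $f^{-1}(\cali L)=\cali L.$ The set $\cali A$ consists of the isolated points of $E$ and of the points of superattracting cycles of the rational maps $f^j_{|L}.$ The sets $E,$ $\cali L$ and $\cali A$ are the same for $f$ and for its iterates. In Theorem \ref{th main} we can split $\cali N$ into residue classes, replace $f$ by an iterate and $\gamma$ by some $\gamma_i.$ We therefore assume from now on that $f^{-1}(L)=L$ for each line $L$ of $\cali L.$

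\begin{lemma}\label{le loja line}
Let $L$ be a line of $\cali L$ and $a\in L\setminus\cali A.$ There is $N\geq1$ such that, for all $k\geq1$ and $p\in\PP^2,$
$$\dist(p,f^{-k}(a))^N\leq C_k\big(\dist(f^k(p),a)+\dist(p,L)\big).$$
\end{lemma}
\begin{proof}
A backward orbit of $a$ in $L$ meets each critical point of $f_{|L}$ at most once. Hence, the local degrees of $f^k_{|L}$ above $a$ are bounded by some $N$ independent of $k.$ This proves the inequality for $p\in L.$ In general, we apply it to a point of $L$ nearest to $p$ and use that $f^k$ is Lipschitz.
\end{proof}

\section{Subharmonic functions and logarithmic derivatives}\label{sec sh}
Let $F$ be a lift of $f$ to $\CC^3$ and $G=\lim d^{-n}\log\|F^n\|.$ This function is a continuous potential of $T$ on $\CC^3\setminus\{0\},$ and $G\circ F=dG$ (see \cite{fs2}). For a homogeneous polynomial $P$ of degree $s$ and a point $a,$ represented by a unit vector, we define two functions on $\PP^2$ by
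$$\|P\|:=|P(X)|e^{-sG(X)},\qquad \rho_a:=\|X\wedge a\|e^{-G(X)}.$$
The second one is comparable with $\dist(\cdot,a),$ uniformly in $a.$

Set $\mu:=\gamma^*T$ and fix a smooth area form $\omega$ on $B.$ Let $\SH(s)$ be the set of functions $v$ on $B$ which are locally the sum of a subharmonic function and a continuous one, and which satisfy $dd^cv\geq-s(\mu+\omega).$ Since $\gamma_n^*T=d^n\mu,$ the function $d^{-n}\log\|P\|\circ\gamma_n$ is in $\SH(s)$ unless it is identically $-\infty,$ and $d^{-n}\log\rho_a\circ\gamma_n$ is in $\SH(1).$ As $\mu$ has continuous potentials, the compactness theorem for subharmonic functions and Hartogs' lemma \cite[Chapter III]{ho} give the following.

\begin{lemma}\label{le compact}
The functions $v\in\SH(s)$ with $\max v=0$ form a compact subset of $L^1(B),$ and satisfy $\|v\|_{L^1}\leq Cs$ with $C$ independent of $s.$ If $v_n\to v$ in $\SH(s)$ for the $L^1$ norm, then $\limsup\max_Kv_n\leq\max_Kv$ for every compact set $K.$
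\end{lemma}

In particular, a sequence in $\SH(s)$ which is bounded from above has a limit after extraction. Either it tends uniformly to $-\infty,$ or it converges in $L^1$ and almost everywhere to an element of $\SH(s).$ If the limit is negative at a point, then the terms of the sequence are eventually less than some $-c$ on a fixed disc around this point. We will use this remark repeatedly.

The next lemma is a standard tool in the asymptotic study of differential equations, see e.g. \cite{br}.

\begin{lemma}\label{le logder}
Let $h_n\to\infty$ and let $w_n$ be non-zero meromorphic functions on $B$ of degree $O(h_n).$ Assume that $h_n^{-1}\log|w_n|+c_n\to v$ in $L^1(B)$ for some constants $c_n.$ Then $v$ is in the Sobolev space $W^{1,1}$ and, after extraction, we have almost everywhere
$$\frac1{h_n}\frac{\dot w_n}{w_n}\to2\frac{\partial v}{\partial t},\qquad \frac1{h_n^2}\frac{d}{dt}\Big(\frac{\dot w_n}{w_n}\Big)\to0.$$
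\end{lemma}
\begin{proof}
On a disc, $\log|w_n|+h_nc_n$ is the sum of $O(h_n)$ terms $\pm\log|t-t_i|$ and of a harmonic function with $L^1$ norm $O(h_n).$ So, on a smaller disc,
$$\dot w_n/w_n=\sum\pm(t-t_i)^{-1}+H_n,$$
where $H_n$ is holomorphic and $H_n,\dot H_n$ are $O(h_n).$ Convolution with $1/t$ is compact from measures to $L^1_{loc}.$ Hence $h_n^{-1}\dot w_n/w_n$ is relatively compact in $L^1_{loc},$ and its limit can only be $2\partial v/\partial t.$ Finally, the integral of $|\sum\pm(t-t_i)^{-2}|^{3/4}\leq\sum|t-t_i|^{-3/2}$ is $O(h_n).$ Therefore the second sequence tends to $0$ in measure.
\end{proof}

\section{Contraction of discs}\label{sec disc}
We first show that a disc can be contracted at the maximal rate only towards $E.$

\begin{lemma}\label{le contraction}
Let $\Delta\subset B$ be a disc. Assume that $\diam\gamma_n(\Delta)\leq e^{-cd^n}$ and that $\gamma_n(\Delta)$ tends to a point $a$ along $\cali N.$ Then $a\in E.$
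\end{lemma}
\begin{proof}
Let $j\geq0$ and $p\in\gamma_j(\Delta).$ The curve $\gamma_j(B)$ meets the line orthogonal to $p,$ so the maximum of $d^{-j}\log\rho_p\circ\gamma_j$ is $O(d^{-j}).$ The $L^1$ bound of Lemma \ref{le compact} gives $\diam\gamma_j(\Delta)\geq e^{-Cd^j},$ with $C$ independent of $j.$ Fix $k$ and take $j=n-k.$ By Lemma \ref{le loja},
$$e^{-Cd^{n-k}}\leq C_k\,e^{-cd^n/\kappa_{-k}(a)}.$$
Letting $n\to\infty,$ we get $\kappa_{-k}(a)\geq cd^k/C$ for all $k.$
\end{proof}

In the rest of the paper, we assume the hypotheses of Theorem \ref{th main}. We call a disc \textit{deep} if $\dist(\gamma_n,Y)\leq e^{-cd^n}$ on it, for some $c>0$ and all large $n\in\cali N.$

\begin{proposition}\label{pro deep}
Let $\Delta$ be a deep disc. If $t$ is interior to $\Delta,$ no limit point of $(\gamma_n(t))_{n\in\cali N}$ belongs to $E.$ Moreover, $d^{-n}\log\diam\gamma_n(\Delta)\to0$ along $\cali N.$
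\end{proposition}
\begin{proof}
The second assertion follows from the first one and Lemma \ref{le contraction}. Assume that $\gamma_n(t)\to a\in E$ after extraction. Then $a\in Y,$ so $a\in L\setminus\cali A$ for a line $L$ of $\cali L.$ Choose a linear equation $P_L$ of $L$ with $P_L\circ F=P_L^d,$ and set $g:=\log\|P_L\|\circ\gamma.$ This function is continuous with values in $[-\infty,\infty),$ superharmonic outside $\gamma^{-1}(L),$ and
$$\log\dist(\gamma_n,L)=d^ng+O(1).$$
In particular $g(t)<0.$ After extraction, $d^{-n}\log\rho_a\circ\gamma_n$ has a limit $u,$ with $\max u=0$ and $g\leq u.$ On a small disc around $t,$ the map $\gamma_n$ is within $e^{-cd^n}$ of both $Y$ and $L.$ As $Y\cap L$ is finite, Lojasiewicz's inequality gives $u(t)<0.$ Let $\Omega$ be the component of the open set $\{u<0\}$ which contains $t.$ Its boundary is not empty. We claim that $g=0$ on $\partial\Omega.$

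By a diagonal extraction, $d^{-(n-k)}\log\rho_b\circ\gamma_{n-k}$ has a limit $u_{k,b}$ for all $k$ and all $b\in f^{-k}(a).$ These limits have maximum $0.$ For a fixed $k,$ the open sets $\{u_{k,b}<0\}$ are disjoint, and they lie in $\{u<0\}$ because $f^k$ is Lipschitz. Apply Lemma \ref{le loja line} to $\gamma_{n-k}$ on small discs of $\Omega.$ We find that, at each point of $\Omega,$
$$u_{k,b}\leq N^{-1}\max(d^ku,g)<0$$
for some $b.$ Since $\Omega$ is connected, $b=b_k$ does not depend on the point. We also have $u_{k,b_k}=0$ on $\partial\Omega.$ Let $u_\infty$ be a limit of these functions as $k\to\infty.$ Then $u_\infty\leq g/N$ on $\Omega$ and, by Lemma \ref{le compact}, $u_\infty=0$ on $\partial\Omega.$ A connected open set is not thin at any of its boundary points \cite[Theorem 3.8.3]{ransford}. This means that the value of $u_\infty$ at such a point is its upper limit from $\Omega.$ The claim follows.

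So $g$ is negative on $\Omega$ and vanishes on $\partial\Omega.$ By the minimum principle, $\Omega$ contains a point $t'$ of $\gamma^{-1}(L).$ As $u(t')<0,$ we get $\dist(\gamma_n(t'),a)\leq e^{-cd^n},$ which contradicts \eqref{eq hyp}.
\end{proof}

\section{Differential equations of plane curves}\label{sec ode}
Let $Z$ be an irreducible curve of degree $\delta.$ Choose coordinates such that $[0:0:1]\notin Z,$ and set $x=X_1/X_0,$ $y=X_2/X_0.$ The curve has an affine equation $\Phi(x,y),$ monic of degree $\delta$ in $y.$ We say that a polynomial $Q(x,y_0,y_1,y_2)$ \textit{vanishes on} $Z$ if it does when $y_j=d^jy/dx^j$ is computed along $Z.$ Its \textit{order} is the largest $j$ such that it involves $y_j.$

\begin{lemma}\label{le siegel}
Let $q=\lceil5\delta^{2/3}\rceil.$ There is a polynomial $Q$ of degree at most $q$ and of order $\nu\in\{0,1,2\}$ which vanishes on $Z,$ and such that $\partial Q/\partial y_\nu$ does not.
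\end{lemma}
\begin{proof}
The polynomials of degree at most $q$ form a space of dimension larger than $q^4/24.$ Along $Z,$ we have $y_1=-\Phi_x/\Phi_y,$ and $\Phi_y^3y_2$ is a polynomial of degree at most $3\delta-3.$ So $\Phi_y^{3q}Q$ becomes a polynomial of degree at most $3q\delta$ in $(x,y).$ Modulo $\Phi,$ these polynomials form a space of dimension at most $\delta(3q\delta+1)\leq4q\delta^2<q^4/24.$ Hence some $Q\neq0$ vanishes on $Z.$ It involves one of the $y_j,$ as $x$ is not constant on $Z.$ It remains to choose $Q$ of minimal order $\nu,$ and then of minimal degree in $y_\nu.$
\end{proof}

We now take $w=\Phi(x,y)$ as the unknown. Let $y$ be any germ of function of $x,$ and set $w_j=d^jw/dx^j$ and $\cali R=\CC[x,y,1/\Phi_y].$ We have $y_1=(w_1-\Phi_x)/\Phi_y$ and $y_2-w_2/\Phi_y\in\cali R[w_1].$ Since $Q$ vanishes on $Z,$ we can write
\begin{equation}\label{eq Q}
Q(x,y,y_1,y_2)=\sum_{j=0}^\nu R_jw_j+R_*,
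\end{equation}
where $R_j\in\cali R,$ and $R_*\in\cali R[w_1,\ldots,w_\nu]$ has only terms of degree at least $2.$ On $Z,$ we have $R_\nu=\Phi_y^{-1}\partial Q/\partial y_\nu\not\equiv0.$ Let $\Sigma\subset\PP^1$ be the finite set formed by $\infty$ and by the values of $x$ at the points of $Z$ where $\Phi_y$ or $R_\nu$ vanishes.

Near $b\in\Sigma$ we use the variable $z$ given by $x=b+e^{-z},$ or by $x=e^z$ if $b=\infty.$ Derivatives with respect to $z$ are denoted by $w',$ $w''$ or $w^{(j)}.$ A \textit{Puiseux function} is a convergent Laurent series in $e^{-z/k},$ for some $k\geq1,$ with finitely many negative powers. These functions form an algebraically closed field. A non-zero Puiseux function $\sigma$ is equivalent to some $\sigma_0e^{\rho z}$ as $\re z\to\infty,$ with $\sigma_0\in\CC^*$ and $\rho\in\mathbb Q,$ and it satisfies $\sigma'=O(\sigma).$

\begin{lemma}\label{le local}
Assume that $\nu\geq1.$ There is a constant $C_0$ with the following property. Let $y(z)$ be continued along a path on which $\re z\geq C_0$ and $J:=\max_{j\leq\nu}|w^{(j)}|\leq e^{-C_0\re z}.$ Then $|y|\leq e^{C_0\re z}$ and
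\begin{equation}\label{eq local}
\Big|w^{(\nu)}-\sum_{j<\nu}a_jw^{(j)}\Big|\leq e^{C_0\re z}\big(|Q|+J^2\big)
\end{equation}
on this path. The $a_j$ are Puiseux functions, taken from a finite list and determined by the initial point of the path.
\end{lemma}
\begin{proof}
The roots of $\Phi(x,\cdot)$ are distinct Puiseux functions. So there is $C$ such that, for $\re z$ large, the set $\{y\,|\,|\Phi(x,y)|<e^{-C\re z}\}$ has one component around each root, and $w$ is a coordinate on each component. On this set, $|y|$ and $1/|\Phi_y|$ are bounded by a power of $e^{\re z}.$ Along the path, $y$ stays in the component of one root $\beta.$ By Cauchy's inequality in the variable $w,$ the difference $R_j(x,y)-R_j(x,\beta)$ is bounded by $|w|$ times a power of $e^{\re z}.$ In \eqref{eq Q}, we express the $w_j$ in terms of the $w^{(j)}$ and divide by the coefficient of $w^{(\nu)}$ at $y=\beta,$ which is a non-zero Puiseux function. This gives \eqref{eq local}.
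\end{proof}

To follow the solutions, we use the usual invariant cone argument. Pairs of complex numbers are given the maximum norm.

\begin{lemma}\label{le cone}
Let $W=(V,V_*)$ be a non-vanishing $\cali C^1$ function of $r\in[0,r_0]$ and let $a>0.$ Assume that, for some functions $\lambda,\lambda_*$ with $\re\lambda\geq a,$
$$\Big|\frac{dV}{dr}-\lambda V\Big|\leq\frac a4|W|,\qquad\Big|\frac{dV_*}{dr}-\lambda_*V_*\Big|\leq\frac a4|W|.$$
Assume either that $\re\lambda_*\geq a,$ or that $\re\lambda_*\leq0$ and $|V(0)|\geq|V_*(0)|.$ Then $\log|W|$ increases at speed at least $a/2.$ In the second case, $|V|\geq|V_*|$ on $[0,r_0].$
\end{lemma}
\begin{proof}
The first case is clear. In the second one, $\log|V/V_*|$ has derivative at least $a/2$ wherever it vanishes. Hence $|W|=|V|$ on the whole interval.
\end{proof}

\section{Equidistribution on curves}\label{sec equi}
We prove Theorem \ref{th main} by contradiction. We can assume that $Y$ is irreducible, with equation $P.$ Replacing $B$ by a ramified covering, we can also assume that $B$ has positive genus. The functions $u_n:=d^{-n}\log\|P\|\circ\gamma_n$ satisfy
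$$dd^cu_n=d^{-n}\gamma_n^*[Y]-s\mu,\qquad\limsup\max u_n\leq0.$$
If the theorem is false then, after extraction, $u_n-\max u_n$ tends to a non-constant function $v$ with $\max v=0.$ We can assume that $u_n$ has a limit $u\leq v,$ possibly equal to $-\infty.$ Every disc in the open set $\Omega:=\{u<0\}$ is deep. Fix $\epsilon>0$ and a disc $\Delta\subset\Omega$ on which $v\leq-\epsilon.$ By Lemma \ref{le compact}, there is $C_\Delta$ such that, for any $j>0,$ a function of $\SH(j)$ with maximum $0$ is at least $-C_\Delta j$ on a subset of $\Delta$ of positive measure.

The first step is to move this disc backwards.

\begin{lemma}\label{le choice}
There are an integer $m,$ an irreducible component $Z=\{P_Z=0\}$ of $f^{-m}(Y),$ of degree $\delta,$ and a number $M\geq4(7C_\Delta+3)q,$ where $q=\lceil5\delta^{2/3}\rceil,$ with the following properties. Set
$$h:=d^{n-m},\quad\varphi:=\gamma_{n-m},\quad U_n:=h^{-1}\log\|P_Z\|\circ\varphi,\quad A_n:=-\max U_n.$$
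After extraction, $U_n\to u_Z$ and $U_n+A_n\to v_Z,$ where $u_Z\leq v_Z$ and $v_Z\leq-M$ on $\Delta.$ The set $\Omega_Z:=\{u_Z<0\}$ is contained in $\Omega.$ If a homogeneous polynomial $P'$ is not divisible by $P_Z,$ every limit of $h^{-1}\log\|P'\|\circ\varphi$ vanishes on $\Omega_Z.$
\end{lemma}
\begin{proof}
Fix $m$ and factor $P\circ F^m=\prod P_Z^{\kappa_Z}$ over the components $Z$ of $f^{-m}(Y).$ After extraction, the limits $u_Z\leq v_Z\leq0$ exist for each $Z,$ and $u=d^{-m}\sum\kappa_Zu_Z.$ So $\Omega$ is the union of the $\Omega_Z.$ Assume that a limit of $h^{-1}\log\|P'\|\circ\varphi$ is negative at a point of $\Omega_Z.$ Then, along a subsequence, $\varphi$ maps a disc around this point within $e^{-ch}$ of the finite set $\{P_Z=P'=0\}.$ As $\gamma_n=f^m\circ\varphi,$ this contradicts Proposition \ref{pro deep}. This proves the last assertion. In particular, the open sets $\Omega_Z$ are disjoint. We choose $Z$ so that $\Delta\subset\Omega_Z.$

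We claim that $v=d^{-m}\kappa_Zv_Z$ on $\Delta.$ If $\max u=0,$ then $\max u_Z=0.$ So $u=v,$ $u_Z=v_Z$ and the claim is clear. Otherwise $\Omega=B,$ hence $\Omega_Z=B$ and the limits given by the other components vanish. Then $v-d^{-m}\kappa_Zv_Z$ is constant, and it is zero since both terms have maximum $0.$

Therefore $v_Z\leq-M$ on $\Delta$ for $M:=\epsilon d^m/\kappa_Z.$ Since $\kappa_Z\delta\leq sd^m,$ we have $\delta\leq sM/\epsilon.$ Fix a point $a\in Y\setminus E.$ The local degree of $f^m$ is at least $\kappa_Z$ at every point of $Z,$ so $M\geq\epsilon d^m/\kappa_{-m}(a).$ This bound tends to infinity with $m,$ hence so does $M/q.$ It is enough to fix $m$ large at the beginning.
\end{proof}

We apply Section \ref{sec ode} to $Z$ and keep its notations. We view $x,$ $y,$ $w=\Phi(x,y)$ and the elements of $\cali R$ as meromorphic functions on $B,$ by composition with $\varphi.$ They depend on $n$ and have degree $O(h).$

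\begin{lemma}\label{le ae}
After extraction, the following holds at almost every point of $\Omega_Z.$
\begin{enumerate}
\item $h^{-1}\log|w|+A_n\to v_Z,$ $\ h^{-1}\dot w/w\to2\partial v_Z/\partial t\ $ and $\ \frac d{dt}(\dot w/w)=o(h^2).$
\item $|x|+|y|\leq e^{o(h)}.$ If $R$ is one of the functions $\Phi_y,$ $R_\nu,$ $x$ or $x-b$ with $b\in\Sigma\cap\CC,$ then $\log|R|=o(h)$ and $\dot R/R=o(h).$
\item $\log|\dot x|=o(h),$ $\ \ddot x/\dot x=o(h)\ $ and $\ |\dot x|\leq h^{3/4}(1+|x|^2)$ for $n$ large.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $w=P_Z/X_0^\delta$ up to a constant, and each function $R$ is a quotient of homogeneous polynomials not divisible by $P_Z.$ So 1 and 2 follow from Lemmas \ref{le choice} and \ref{le logder}.

The functions $h^{-1}\log\|X_0dX_1-X_1dX_0\|,$ defined with a smooth metric on the canonical bundle $K_B,$ are in $\SH(2)$ for $n$ large, or identically $-\infty.$ The integral of the square of this norm is bounded by a multiple of the area of $\varphi,$ which is $O(h).$ So, after extraction, they have a non-positive limit. Assume that it is negative at a point of $\Omega_Z.$ On a disc around this point, $\varphi$ is within $e^{-ch}$ of $Z,$ hence far from $[0:0:1],$ and the spherical derivative of $x$ is at most $e^{-ch}.$ The projection $x:Z\to\PP^1$ is finite and its fibers vary in a H\"older way. So the image of the disc by $\varphi$ has diameter at most $e^{-c'h},$ which contradicts Proposition \ref{pro deep}.

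Hence the limit vanishes on $\Omega_Z.$ Lemma \ref{le logder}, applied to $dx/\alpha$ for a fixed holomorphic form $\alpha\neq0,$ gives the first two assertions of 3. The last one follows from the Borel--Cantelli lemma, since the square of the spherical derivative of $x$ has integral $O(h).$
\end{proof}

In particular, $x$ is not constant, and $Q=Q(x,y,dy/dx,d^2y/dx^2)$ is a meromorphic function on $B.$ At a point where Lemma \ref{le ae} holds, we have $|w|\leq e^{-ch}$ and $|w_j|\leq e^{o(h)}|w|,$ and each element of $\cali R$ is at most $e^{o(h)}.$ So \eqref{eq Q} gives
\begin{equation}\label{eq Q ae}
|Q|\leq e^{o(h)}|w|,\qquad|R_*|\leq e^{o(h)}|w|^2.
\end{equation}
Because $q$ is small compared with $M,$ the smallness of $Q$ spreads from $\Delta$ to $B.$

\begin{lemma}\label{le global}
There are an open set $B_n\subset B$ on which $dx\neq0,$ and a set $\Theta\subset\CC$ of $O(h)$ points, such that $x(\partial B_n)$ is within $e^{-3h/4}$ of $\Theta$ and
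\begin{equation}\label{eq global}
|Q|\leq(1+|x|+|y|)^{7q}e^{-(A_n+2M/3)h}\quad\text{on }B_n.
\end{equation}
Almost every $t\in\Omega_Z$ satisfies $t\in B_n$ and $\dist(x(t),\Theta)\geq e^{-h/4}$ for $n$ large.
\end{lemma}
\begin{proof}
The first and second derivatives of $x$ and $y$ with respect to $t$ have denominators $X_0^2$ and $X_0^3.$ It follows that $\Xi:=X_0^{7q}\,Q\,(dx)^{3q}$ is a holomorphic section of $\varphi^*\cali O(7q)\otimes K_B^{3q}.$ Unless $\Xi=0,$ the function $h^{-1}\log\|\Xi\|$ is in $\SH(7q)$ for $n$ large. By \eqref{eq Q ae}, it is at most $-A_n-M+o(1)$ at almost every point of $\Delta.$ By Lemma \ref{le compact} and the choice of $C_\Delta,$
$$h^{-1}\log\max_B\|\Xi\|\leq-A_n-M+7C_\Delta q+o(1).$$

Let $(\alpha_i)$ be a basis of holomorphic $1$-forms on $B.$ They have no common zero. The functions $g_i:=dx/\alpha_i$ are non-constant, of degree $O(h).$ By the coarea formula and the Cauchy--Schwarz inequality, there is a regular level curve $\{|g_i|=\epsilon_i\},$ with $e^{-h}\leq\epsilon_i\leq e^{1-h},$ whose length for $|\alpha_i|$ is $O(h^{1/2}).$ It has at most $\deg g_i$ components, and its image by $x$ has length $O(h^{1/2}e^{-h}).$ We form $\Theta$ by taking one point in the image of each component, for each $i.$ Let $B_n$ be the set where $|g_i|>\epsilon_i$ for all $i.$ On it, we have $\|dx\|\gtrsim e^{-h}$ and $\|X_0\|\gtrsim(1+|x|+|y|)^{-1}.$ This gives \eqref{eq global}, since $(7C_\Delta+3)q\leq M/4.$

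In a given disc, the set where $|\dot x|\geq e^{-h/8}$ and $\dist(x,\Theta)<e^{-h/4}$ has area $O(h^2e^{-h/4}),$ by a change of variables. The last assertion follows from the Borel--Cantelli lemma and Lemma \ref{le ae}.
\end{proof}

The function $v_Z$ belongs to $W^{1,1}(B),$ has maximum $0$ and is at most $-M$ on $\Delta.$ So its truncation to $[-M/4,-M/8]$ is not almost everywhere constant, and has a non-zero gradient on a set of positive measure. We can therefore fix a point $t_0\in\Omega_Z$ where the almost everywhere assertions of Lemmas \ref{le ae} and \ref{le global} hold, with $-M/4<v_Z(t_0)<-M/8$ and $\partial v_Z/\partial t\neq0.$ At this point,
\begin{equation}\label{eq t0}
e^{-(A_n+M/4)h}\leq|w|\leq e^{-Mh/8},\qquad h\lesssim|\dot w/w|\lesssim h.
\end{equation}
By \eqref{eq global}, we have
\begin{equation}\label{eq error}
|Q|\leq e^{-Mh/3}|w(t_0)|\quad\text{at the points of $B_n$ where }|x|+|y|\leq e^{o(h)}.
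\end{equation}
After extraction, $\varphi(t_0)$ tends to a point $p\in Z.$ Set $b:=x(p)\in\PP^1.$ The next lemma says that $b$ is an irregular singular point of the linearized equation.

\begin{lemma}\label{le irregular}
We have $\nu\geq1$ and $b\in\Sigma.$ Let $z_0$ be a value at $t_0$ of the variable $z$ attached to $b,$ and set $\ell:=\re z_0.$ Then $\log h\lesssim\ell=o(h).$ After extraction, the polynomial $\zeta^\nu-\sum_{j<\nu}a_j\zeta^j$ given by Lemma \ref{le local} at $t_0$ is independent of $n.$ It has a root $\sigma\sim\sigma_0e^{\rho z}$ with $\rho>0,$ such that $w'/w\sim\sigma(z_0)$ at $t_0.$
\end{lemma}
\begin{proof}
All quantities are evaluated at $t_0.$ By \eqref{eq Q}, \eqref{eq Q ae} and \eqref{eq error}, we have $\sum R_jw_j/w=O(e^{-ch}).$ This excludes $\nu=0,$ since $\log|R_\nu|=o(h).$ Moreover, by Lemma \ref{le ae} and \eqref{eq t0},
\begin{equation}\label{eq wkb}
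\frac{w_2}{w}=\frac1{\dot x^2}\Big[\Big(\frac{\dot w}w\Big)^2+\frac d{dt}\Big(\frac{\dot w}w\Big)-\frac{\dot w}w\,\frac{\ddot x}{\dot x}\Big]\sim\Big(\frac{w_1}w\Big)^2.
\end{equation}
If $b\notin\Sigma,$ the $R_j$ and $1/R_\nu$ are bounded while $|w_1/w|\gtrsim h^{1/4}.$ This is impossible, so $b\in\Sigma.$

Lemma \ref{le ae} gives $\ell=o(h),$ $\dot z=o(h),$ $\ddot z/\dot z=o(h)$ and $|\dot z|\lesssim h^{3/4}e^\ell.$ So $\zeta:=w'/w$ tends to infinity, $h^{1/4}e^{-\ell}\lesssim|\zeta|\leq e^{o(h)},$ and $w''/w\sim\zeta^2$ as in \eqref{eq wkb}. Hence Lemma \ref{le local} applies and gives $\zeta^\nu-\sum a_j\zeta^j=o(\zeta^\nu).$ Therefore $\zeta\sim\sigma(z_0)$ for a root $\sigma,$ which we can take independent of $n.$ It is an unbounded Puiseux function, so $\rho>0.$ Finally, $h^{1/4}e^{-\ell}\lesssim e^{\rho\ell}$ gives $\log h\lesssim\ell.$
\end{proof}

We now show that $w$ oscillates too much, on a set where $\varphi$ is very close to $p,$ to be approximated by a function of degree $o(h).$

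\begin{proposition}\label{pro fan}
There are constants $c_1,C_1>0$ such that, for $n$ large, there is a connected set $K\subset B$ with the following properties. On $K,$ we have $\dist(\varphi,p)\leq e^{-c_1\ell}.$ Every meromorphic function $\psi$ on $B$ with $|\psi-w|\leq e^{-2C_1\ell}$ on $K$ has degree at least $c_1h.$
\end{proposition}
\begin{proof}
\textit{Step 1: a frame.} We define a vector $W=(V,V_*).$ If $\nu=1,$ we set $W=(w,w),$ $\sigma_*=\sigma$ and $\tau=1.$ If $\nu=2,$ let $\sigma_*$ be the second root and let $\tau\in\PP^1$ be the limit of $\sigma_*/\sigma$ as $\re z\to\infty.$ We set
$$V_*=w'-\sigma w,\qquad V=\begin{cases}w'-\sigma_*w&\text{if }\tau\neq1,\\ \sigma w/20&\text{if }\tau=1.\end{cases}$$
If $\tau\neq1,$ then $|\sigma-\sigma_*|\gtrsim|\sigma|+|\sigma_*|$ and $V-V_*=(\sigma-\sigma_*)w.$ In this case, Lemma \ref{le irregular} gives $|V|>|V_*|$ at $t_0.$ Wherever the left-hand side of \eqref{eq local} is at most $|W|,$ a direct computation gives
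\begin{equation}\label{eq frame}
V'=\sigma V+\iota\,\sigma V_*+O(|W|),\qquad V_*'=\sigma_*V_*+O(|W|),
\end{equation}
where $\iota=1/20$ if $\nu=2$ and $\tau=1,$ and $\iota=0$ otherwise.

\textit{Step 2: lifting paths.} The paths of Step 3 start at $z_0$ and lie in a strip $\ell/2\leq\re z\leq C\ell.$ In this proof, the constants $C$ do not depend on $C_1.$ In the strip, $|W|$ and $\max_{j<\nu}|w^{(j)}|$ agree up to a factor $e^{C\ell}.$ We fix $C_1$ large and set
$$\Lambda:=C_1\ell,\qquad H:=\min\big(Mh,\,-\Lambda-\log|W(t_0)|\big).$$
Since $\Lambda=o(h)$ and $|W(t_0)|=e^{o(h)}|w(t_0)|,$ we have $Mh/9\leq H\leq Mh.$

Consider a path in the strip along which $\dist(x,\Theta)>e^{-3h/4}.$ Its lift from $t_0$ by the ramified covering $x:B\to\PP^1$ cannot meet $\partial B_n,$ so it stays in $B_n.$ We claim that \eqref{eq frame} holds on this lift, together with $J\leq e^{C\ell}|W|$ and $|x|+|y|\leq e^{C\ell},$ as long as
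$$|W(t_0)|/2\leq|W|\leq e^H|W(t_0)|.$$
Indeed, we then have $|W|\leq e^{-\Lambda}.$ At $t_0$ we have $J<e^{-\Lambda/2}.$ While $J\leq e^{-\Lambda/2},$ Lemma \ref{le local} applies, and \eqref{eq error} gives $|Q|\leq e^{-Mh/4}|W|.$ So \eqref{eq local} gives $J\leq e^{C\ell}|W|<e^{-\Lambda/2},$ and this bound persists by continuity. The right-hand side of \eqref{eq local} is then at most $|W|,$ which proves the claim.

\textit{Step 3: a fan of rays.} We use the variable $\xi=\sigma_0e^{\rho z}/\rho,$ for which $d\xi/dz\sim\sigma.$ A \textit{ray} with center $\xi_1$ is a path $\xi=\xi_1+re^{i\theta},$ $0\leq r\leq Ch.$ We only use directions $|\theta|\leq\pi/3,$ and rays on which $|\xi|\gtrsim|\xi_1|.$ Along such a ray, $\re z$ decreases by $O(1)$ at most and increases by $O(\log h)=O(\ell)$ at most. So a path made of one or two rays stays in a strip as above.

In this strip, $|d\xi/dx|=e^{o(h)}.$ Let $j=1$ or $2,$ and assume that $\dist(x,\Theta)\geq e^{-jh/4}$ at the center. As $\Theta$ has $O(h)$ points, we have $\dist(x,\Theta)>e^{-(j+1)h/4}$ on the whole ray, except for a set of directions of measure $o(1).$ We always discard these directions. We use $j=1$ for a first ray and $j=2$ for a second one, so Step 2 applies.

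We will find a center and a set $I$ of directions, with $|I|\gtrsim1,$ having the following property. On the ray of direction $\theta\in I,$ the function $\log|W/W(t_0)|$ is increasing, and takes the values $H-\Lambda$ and $H$ at times $r_1$ and $r_2$ such that
\begin{equation}\label{eq ratio}
r_2-r_1\lesssim(\Lambda/h)\,r_1.
\end{equation}
Here $|W/W(t_0)|$ stands for the quotient of the norms. On a ray, \eqref{eq frame} has the form of Lemma \ref{le cone}, with $\lambda=e^{i\theta}(1+o(1)),$ $\lambda_*=\lambda\sigma_*/\sigma$ and errors at most $(\iota+o(1))|W|.$ In particular, $\re\lambda\geq1/3.$

Assume first that $\tau\neq\infty.$ We take the center $\xi_1=\xi(z_0).$ Fix two disjoint compact intervals in $[-\pi/3,\pi/3],$ on which $\re(\tau e^{i\theta})$ does not vanish if $\tau\neq0.$ One of them, say $I,$ is at distance $\gtrsim1$ from the direction of $-\xi_1.$ On its rays, $|\xi|\gtrsim|\xi_1|+r.$ Lemma \ref{le cone} applies with a constant $a$ depending only on $\tau.$ If $\tau=1$ we take $a=1/3,$ and if $\tau=0$ we include $\lambda_*V_*$ in the error. So $\log|W|$ increases at a speed between two positive constants. Hence $r_1\gtrsim h$ and $r_2-r_1\lesssim\Lambda,$ which gives \eqref{eq ratio}.

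Assume now that $\tau=\infty,$ and fix a small constant $\eta>0.$ We first follow one ray from $\xi(z_0)$ on which $|\xi|\gtrsim|\xi(z_0)|+r.$ While $|V|\geq|V_*|,$ the function $\log|W|$ increases at a speed between $1/4$ and $2.$ We stop when $|V|=|V_*|,$ or when $\log|W|$ has increased by $(1-\eta)H.$

In the first event, we exchange the roles of $(\sigma,V)$ and $(\sigma_*,V_*),$ and define $\xi$ with $\sigma_*.$ This is the case $\tau=0,$ and the previous argument applies with the stopping point as center. The remaining increase is at least $\eta H\gtrsim h,$ so \eqref{eq ratio} holds.

In the second event, the stopping point $\xi_1$ satisfies $|\xi_1|\geq cH,$ with $c$ independent of $\eta.$ We take it as center and use rays of length $6\eta H.$ On them, $z$ varies by $O(\eta),$ so $\sigma_*/\sigma=\tau_1(1+O(\eta)),$ where $\tau_1$ is the value at the center and $|\tau_1|\to\infty.$ Choose an interval $I$ of length $1/2$ on which $|\re(\tau_1e^{i\theta})|\geq|\tau_1|/4.$ If $\eta$ is small, then on each ray either $\re\lambda_*\leq0$ or $\re\lambda_*\geq|\tau_1|/8.$ By Lemma \ref{le cone}, $\log|W|$ increases at speed at least $1/6,$ so $r_1$ and $r_2$ exist. If $|V|\geq|V_*|$ on $[0,r_1],$ then $r_1\gtrsim h$ and $r_2-r_1\leq6\Lambda.$ Otherwise, we have $\re\lambda_*\geq|\tau_1|/8,$ and $|V_*|>|V|$ at some time before $r_1.$ This inequality persists, because $\log|V_*/V|$ has a positive derivative wherever it vanishes. So the speed of $\log|W|$ is $\gtrsim|\tau_1|$ on $[r_1,r_2],$ while it is always $\lesssim|\tau_1|.$ Hence $r_1\gtrsim h/|\tau_1|$ and $r_2-r_1\lesssim\Lambda/|\tau_1|.$ This proves \eqref{eq ratio} in all cases.

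\textit{Step 4: length and area.} Let $K$ be the union of the lifts of the preliminary ray, if any, and of the segments $[0,r_2]$ for $\theta\in I.$ It is connected and contains $t_0.$ On $K,$ the spherical distance from $x$ to $b$ is $O(e^{-\ell/2})$ and $|w|\leq e^{-\ell}.$ By Lojasiewicz's inequality, $\varphi(K)$ is within $e^{-c\ell}$ of the finite set $Z\cap\{x=b\},$ hence of $p.$

Fix $\theta\in I$ and set $D:=e^H|W(t_0)|,$ the value of $|W|$ at $r_2.$ At time $r_1,$ we have $|w|\leq e^{C\ell-\Lambda}D\leq e^{-3\Lambda/4}D.$ We claim that $|w|\geq e^{-\Lambda/4}D$ somewhere on $[r_1,r_2].$ This is clear if $\nu=1,$ or if $|w|\geq|w'|$ at $r_2.$ Otherwise $|w'|\geq e^{-C\ell}D$ at $r_2,$ and $|w''|\leq e^{C\ell}D$ on $[r_1,r_2].$ In the variable $z,$ this arc has bounded curvature, and length at least $e^{-C\ell}$ by \eqref{eq frame}. On a final piece of length $e^{-C'\ell},$ the function $w'$ is nearly constant, so $w$ varies by at least $e^{-(C+C')\ell}D/2.$ The claim follows since $C_1$ is large.

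If $H=Mh,$ this claim and \eqref{eq t0} give a point of $K$ where $|w|\geq e^{(M/2-A_n)h}.$ As $|x|+|y|\leq e^{o(h)}$ on $K,$ this contradicts the definition of $A_n.$ Therefore $D=e^{-\Lambda}.$

Let $\psi$ be as in the statement, and let $\chi$ be the truncation of $\log|\psi|$ to the interval $[-5\Lambda/3,-4\Lambda/3].$ Its Dirichlet integral on $B$ is $2\pi\Lambda\deg(\psi)/3.$ On each segment $[r_1,r_2],$ it takes both extreme values. By the Cauchy--Schwarz inequality and \eqref{eq ratio},
$$\int_{r_1}^{r_2}\Big|\frac{\partial\chi}{\partial r}\Big|^2r\,dr\geq\frac{(\Lambda/3)^2}{\log(r_2/r_1)}\gtrsim\Lambda h.$$
The lift of the fan to $B$ is holomorphic in $\xi.$ It has bounded multiplicity, because $x$ determines $z$ modulo $2\pi i$ and the imaginary part of $z$ has bounded oscillation on the fan. Integrating over $\theta\in I,$ we get $\Lambda\deg\psi\gtrsim\Lambda h.$
\end{proof}

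It remains to use the multiplicities of the iterates once more.

\begin{proof}[End of the proof of Theorem \ref{th main}]
Fix $k\geq1$ and set $\kappa=\kappa_{-k}(p).$ We have $\varphi=f^k\circ\gamma_{n-m-k}.$ By Lemma \ref{le loja}, the connected set $\gamma_{n-m-k}(K)$ is within $C_ke^{-c_1\ell/\kappa}$ of a point $p'$ of $f^{-k}(p).$

In an affine chart at $p,$ write $\Phi=\Phi_1/\Phi_0,$ where $\Phi_1$ and $\Phi_0$ are local equations of $Z$ and of the divisor $\{X_0^\delta=0\}.$ By Step 2 above, we have $|\Phi_0\circ\varphi|\geq e^{-C_2\ell}$ on $K$ for some constant $C_2.$ In an affine chart at $p',$ let $S_i$ be the Taylor polynomial of $\Phi_i\circ f^k$ at $p'$ of degree
$$N:=\lceil3(C_1+C_2)\kappa/c_1\rceil.$$
Since $\ell\to\infty,$ for $n$ large $S_i\circ\gamma_{n-m-k}$ differs from $\Phi_i\circ\varphi$ by at most $e^{-5(C_1+C_2)\ell/2}$ on $K.$ So the meromorphic function $\psi:=(S_1/S_0)\circ\gamma_{n-m-k}$ satisfies $|\psi-w|\leq e^{-2C_1\ell}$ on $K.$ Its degree is at most $Nd^{-k}h\deg\gamma.$ By Proposition \ref{pro fan}, we get $N\deg\gamma\geq c_1d^k.$

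The constants $c_1,$ $C_1$ and $C_2$ do not depend on $k.$ Hence $\kappa_{-k}(p)\geq cd^k$ for all $k,$ and $p\in E.$ So $f^m(p)\in E.$ But $f^m(p)$ is the limit of $\gamma_n(t_0),$ and $t_0\in\Omega$ is interior to a deep disc. This contradicts Proposition \ref{pro deep}.
\end{proof}

\end{document}
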